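\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\SL}{SL(2,\mathbb R)}
\newcommand{\UH}{\mathcal{UH}}
\newcommand{\cC}{\mathcal C_0}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[A dichotomy for the generic spectrum]{A Dichotomy for the Generic Spectrum of CMV and Jacobi Matrices over Minimal Systems}
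\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the minimal homeomorphisms over which CMV and Jacobi matrices have Cantor spectrum for a generic continuous sampling map. This happens if and only if the mean dimension is zero and the gap labels, viewed as functions of the invariant measure, are dense among the continuous affine functions. Neither condition implies the other. If one of them fails, the generic spectrum is the closure of its interior. In mean dimension zero we also identify the interior of the generic spectrum and show that all gaps allowed by gap labelling are open.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an infinite compact metric space and let $T:X\to X$ be a minimal homeomorphism. Evaluating a continuous map along an orbit of $T$ produces the coefficients of a CMV or a Jacobi matrix, and the spectrum of this matrix does not depend on the orbit. We ask for which $T$ the spectrum is a Cantor set for a generic sampling map, and what it looks like for the remaining $T$.

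The link with dynamics is Johnson's theorem \cite{Jo}, proved for CMV matrices by Damanik \emph{et al} \cite{DFLY} and for Jacobi matrices by Marx \cite{Ma}. It identifies the complement of the spectrum with the set of parameters at which the transfer matrix cocycle is uniformly hyperbolic. So the question is which cocycles can be approximated by uniformly hyperbolic ones.

Avila \emph{et al} \cite{ABD09} proved generic Cantor spectrum for Schr\"odinger operators over generalized skew-shifts, that is, over strictly ergodic systems with an infinite almost periodic factor. Jun \cite{Jun} proved the same for CMV and Jacobi matrices. For strictly ergodic systems with a non-periodic finite-dimensional factor, it is shown in \cite{ABD12} that a generic Schr\"odinger operator has all the gaps that gap labelling allows, and Damanik and Li \cite{DL} extended this to CMV and Jacobi matrices. In that setting these results answer Bellissard's question whether Cantor spectrum is generic unless gap labelling forbids it. An appendix of \cite{ABD12} shows that the answer can be negative for more general base dynamics.

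In this paper we settle the problem for all minimal homeomorphisms. There are exactly two obstructions to generic Cantor spectrum. The first is gap labelling, applied to all invariant measures at once. The second is positive mean dimension, and it can be present even when the labels are dense in this strong sense. If neither is present, the generic spectrum is a Cantor set. If either is present, the generic spectrum is the closure of its interior, and the sampling maps with Cantor spectrum form a nowhere dense set.

The main step is to deduce zero mean dimension from the local density of uniform hyperbolicity. We encode the triple overlaps of an open cover in a small perturbation of a cocycle. The unstable direction of a nearby uniformly hyperbolic cocycle then tells us how to shrink the cover so that a fixed proportion of these overlaps disappears.

\section{Statement of results}

Throughout, $X$ and $T$ are as above. A \emph{cocycle} is a map $A\in C^0(X,\SL)$, and $A^n(x)=A(T^{n-1}x)\cdots A(x)$. It is \emph{uniformly hyperbolic}, written $A\in\UH$, if $\|A^n(x)\|\ge c\lambda^n$ for some $c>0$, $\lambda>1$ and all $x\in X$, $n\ge1$. The set $\UH$ is open and is invariant under conjugacies $A(x)\mapsto Q(Tx)^{-1}A(x)Q(x)$ with $Q$ continuous. A cocycle in $\UH$ has an invariant unstable direction, which is uniformly expanded and depends continuously on $x$ and on $A$ (see \cite{Yo}).

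Let $\cM$ be the set of $T$-invariant Borel probability measures, and let $\Aff(\cM)$ be the space of continuous affine real functions on $\cM$ with the supremum norm. The functions $\hat\phi(\mu)=\int\phi\,d\mu$, $\phi\in C^0(X,\R)$, are dense in $\Aff(\cM)$. Put
\begin{gather*}
\Gamma=\{\phi\in C^0(X,\R):\ \phi=\psi\circ T-\psi \bmod 1\text{ for some }\psi\in C^0(X,\R/\Z)\},\\
\cL=\{\hat\phi:\phi\in\Gamma\}\subset\Aff(\cM).
\end{gather*}
We call the countable group $\cL$ the group of \emph{labels}. Its values at a single $\mu$ form the range of the Schwartzman asymptotic cycle of $\mu$.

Let $\ee(t)=(\cos\pi t,\sin\pi t)$ and let $R_t$ be the rotation by the angle $\pi t$. Let $\cC$ be the open set of cocycles homotopic to a constant. Every $A\in\cC$ has a \emph{lift}: a continuous family of increasing homeomorphisms $F_x$ of $\R$ such that $F_x(t+1)=F_x(t)+1$ and $A(x)\ee(t)$ is a multiple of $\ee(F_x(t))$. Cocycles close to $A$ are always given the lift close to $F$. For $\theta\in C^0(X,\R)$, the family $F+\theta$ is a lift of $R_\theta A$. Write $F^n_x=F_{T^{n-1}x}\circ\dots\circ F_x$. The sequence $\int F^n_x(0)\,d\mu$ is additive up to an error of at most $1$, so there is a number $\rho_F(\mu)$ with
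\begin{equation}\label{e.rho}
\Big|\rho_F(\mu)-\frac1n\int F_x^n(0)\,d\mu(x)\Big|\le\frac1n\qquad(n\ge1).
\end{equation}
Thus the \emph{rotation function} $\rho_F$ belongs to $\Aff(\cM)$ and depends continuously and monotonically on $F$. Changing the lift changes it by an element of $\cL$.

For a finite open cover $\cU$ of $X$, let $\mathcal D(\cU)$ be the least $d$ such that $\cU$ has a finite open refinement in which no point lies in more than $d+1$ sets. With $\cU^n=\bigvee_{j=0}^{n-1}T^{-j}\cU$, the \emph{mean dimension} \cite{LW} is
$$\mdim T=\sup_{\cU}\lim_{n\to\infty}\frac{\mathcal D(\cU^n)}n.$$
It vanishes if $X$ is finite-dimensional or $T$ is uniquely ergodic. As usual, a property is \emph{generic} if it holds on a dense $G_\delta$ set.

\subsection{CMV matrices}

Let $\D$ be the open unit disk and let $f\in C^0(X,\D)$. For $x\in X$, let $\mathcal E_x$ be the extended CMV matrix with Verblunsky coefficients $f(T^nx)$, $n\in\Z$ (see \cite{Si}). Its spectrum $\Sigma_f\subset\partial\D$ is independent of $x$ and, as is well known, has no isolated points. For $z=e^{2\pi\ii s}$, the Szeg\H o cocycle is
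$$\frac{e^{-\pi\ii s}}{\sqrt{1-|f(x)|^2}}\begin{bmatrix}z&-\overline{f(x)}\\-f(x)z&1\end{bmatrix}.$$
It preserves the real plane of vectors $(w,\bar w)$. Identifying this plane with $\mathbb C=\R^2$, we obtain the cocycle
$$A_{f,s}(x)=P_{f(x)}R_s,\qquad P_\alpha w=\frac{w-\bar\alpha\bar w}{\sqrt{1-|\alpha|^2}}.$$
Here $\alpha\mapsto P_\alpha$ is a diffeomorphism from $\D$ onto the positive definite symmetric matrices in $\SL$. By \cite{DFLY}, $z\notin\Sigma_f$ if and only if $A_{f,s}\in\UH$. Let $\rho_f(s)\in\Aff(\cM)$ be the rotation function of the lift
$$t\mapsto t+s+\tfrac1\pi\arg\big(1-\overline{f(x)}e^{-2\pi\ii(t+s)}\big).$$
We have $\rho_f(s+1)=\rho_f(s)+1$. On an interval of values of $s$ corresponding to a gap of $\Sigma_f$, the function $\rho_f$ is a constant element of $\cL$, the label of the gap (Lemma~\ref{l.basic}).

\begin{thm}\label{t.cmv}
Let $T$ be a minimal homeomorphism of an infinite compact metric space.
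\begin{enumerate}
\item[(a)] If $\mdim T=0$ and $\cL$ is dense in $\Aff(\cM)$, then $\Sigma_f$ is a Cantor set for generic $f\in C^0(X,\D)$.
\item[(b)] If $\mdim T>0$ or $\cL$ is not dense, then $\Sigma_f$ is the closure of its interior for generic $f$, and the set of $f$ for which $\Sigma_f$ is a Cantor set is nowhere dense.
\item[(c)] If $\mdim T=0$, then for generic $f$ the interior of $\Sigma_f$ is $\{e^{2\pi\ii s}:\rho_f(s)\notin\overline\cL\}$, and every element of $\cL$ in the range of $\rho_f$ is the label of an open gap.
\end{enumerate}
\end{thm}

\subsection{Jacobi matrices}

Fix $a\in C^0(X,(0,\infty))$. For $b\in C^0(X,\R)$ and $x\in X$, consider the operator
$$(H_xu)_n=a(T^nx)u_{n+1}+b(T^nx)u_n+a(T^{n-1}x)u_{n-1}$$
on $\ell^2(\Z)$. Its spectrum $\Sigma_b$ is again independent of $x$ and has no isolated points. By \cite{Ma}, $E\notin\Sigma_b$ if and only if the cocycle
$$A_{b,E}(x)=\frac1{a(x)}\begin{bmatrix}E-b(x)&-1\\a(x)^2&0\end{bmatrix}$$
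is uniformly hyperbolic. Let $\rho_b(E)$ be the rotation function of the lift with $F_x(1/2)=1$. Then $1-\rho_b(E)(\mu)$ is the integrated density of states of $\mu$ \cite{DFZ}. We count the two unbounded components of $\R\setminus\Sigma_b$ as gaps.

\begin{thm}\label{t.jacobi}
Let $T$ be a minimal homeomorphism of an infinite compact metric space, and let $a\in C^0(X,(0,\infty))$ be arbitrary.
\begin{enumerate}
\item[(a)] If $\mdim T=0$ and $\cL$ is dense in $\Aff(\cM)$, then $\Sigma_b$ is a Cantor set for generic $b\in C^0(X,\R)$.
\item[(b)] If $\mdim T>0$ or $\cL$ is not dense, then $\Sigma_b$ is the closure of its interior for generic $b$, and the set of $b$ for which $\Sigma_b$ is a Cantor set is nowhere dense.
\item[(c)] If $\mdim T=0$, then for generic $b$ the interior of $\Sigma_b$ is $\{E:\rho_b(E)\notin\overline\cL\}$, and every element of $\cL$ in the range of $\rho_b$ is the label of an open gap.
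\end{enumerate}
\end{thm}

The case $a\equiv1$ is that of Schr\"odinger operators.

\subsection{Discussion of the results}

If $T$ is strictly ergodic, then $\mdim T=0$ and $\Aff(\cM)=\R$. For a generalized skew-shift, the characters of the almost periodic factor give a dense set of labels, so parts (a) contain the theorems of \cite{Jun}. Parts (c) contain the generic gap opening statements of \cite{ABD12,DL} for continuous sampling maps. Those papers also open a given gap along a continuous path, which we do not attempt.

For finite-dimensional $X$, bounded cocycles are dense outside $\UH$ by \cite[Theorem 4]{ABD12}, and parts (a) could be derived from that result. The density of $\cL$ is the counterpart of the condition on $K_0$ under which Lin and Phillips \cite{LP} prove, for finite-dimensional $X$, that the crossed product has real rank zero.

The next proposition shows that the two conditions in parts (a) are independent.

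\begin{prop}\label{p.examples}
\begin{enumerate}
\item[(i)] If $X$ is a compact connected manifold and $\cL$ is dense, then the number of ergodic measures is at most the first Betti number of $X$.
\item[(ii)] Every minimal homeomorphism $S$ of an infinite compact metric space $Y$ is a factor of a minimal homeomorphism $T$ of $Y\times(\R/\Z)^{\mathbb N}$ that fibers over an irrational rotation, has dense $\cL$, and satisfies $\mdim T\ge\mdim S$. If $Y$ is finite-dimensional, then $\mdim T=0$.
\end{enumerate}
\end{prop}

Furstenberg's minimal skew products of the $2$-torus with infinitely many ergodic measures \cite{Fu} have mean dimension zero, but by (i) they fall under parts (b). Applying (ii) to one of them gives a system with infinitely many ergodic measures that falls under parts (a). Applying (ii) to a minimal system of positive mean dimension \cite{LW} gives a system with dense $\cL$ for which Cantor spectrum is nowhere dense. So Bellissard's question has a negative answer even if gap labelling is imposed for all invariant measures simultaneously.

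We do not treat non-minimal systems, for which the spectrum depends on the orbit.

\section{Results for $\SL$-cocycles}

Both theorems rest on the following result.

\begin{thm}\label{t.cocycle}
Let $A\in\cC$ have the lift $F$.
\begin{enumerate}
\item[(a)] Suppose $\mdim T=0$. Then $A\in\overline\UH$ if and only if $\rho_F\in\overline\cL$. If $\rho_F\in\cL$, then $A$ is a limit of uniformly hyperbolic cocycles with rotation function $\rho_F$.
\item[(b)] Suppose $A\notin\UH$ and a neighborhood of $A$ is contained in $\overline\UH$. Then $\cL$ is dense in $\Aff(\cM)$ and $\mdim T=0$.
\end{enumerate}
\end{thm}

\subsection{Preliminaries}

We use the following standard fact, referred to as (U). If $g$ is a bounded upper semicontinuous function on a compact dynamical system and $\int g<c$ for all invariant probability measures, then for all large $n$ the $n$-th Birkhoff sum of $g$ is everywhere at most $cn$.

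\begin{lem}\label{l.basic}
Let $A\in\cC$ have the lift $F$.
\begin{enumerate}
\item[(i)] If $\rho_F<c$ on $\cM$, there is $C$ with $F^n_x(t)-t\le cn+C$ for all $x,t$ and $n\ge0$. The analogous lower bound holds if $\rho_F>c$.
\item[(ii)] If $A\in\UH$, then $\rho_F\in\cL$, and the rotation function is constant near $A$. Hence $A\in\overline\UH$ implies $\rho_F\in\overline\cL$.
\item[(iii)] For $\phi\in\Gamma$ there is an isometric bijection of $\cC$ that preserves the norms $\|A^n(x)\|$, commutes with $A\mapsto R_sA$, and replaces $\rho_F$ by $\rho_F-\hat\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply (U) to the function $F_x(t)-t$ and the skew product induced by $F$ on $X\times\R/\Z$. The integral of this function against an invariant measure projecting to $\mu$ is $\rho_F(\mu)$.

(ii) Let $\psi:X\to\R/\Z$ be the unstable direction. Put $\phi(x)=F_x(p)-p$, where $p\in\R$ represents $\psi(x)$. Then $\phi\in\Gamma$ and $\rho_F=\hat\phi$. A small perturbation of $A$ changes $\psi$ by a small real function $h$, and so changes $\phi$ by $h\circ T-h$.

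(iii) Let $\phi=\psi\circ T-\psi\bmod1$ and let $p$ represent $\psi(x)$. Replace $A(x)$ by $R_{-p-\phi(x)}A(x)R_p$ and $F_x(t)$ by $F_x(t+p)-p-\phi(x)$. Neither depends on the choice of $p$, and the properties follow since $p+\phi(x)$ represents $\psi(Tx)$.
\end{proof}

The next lemma is a form of Johnson's principle \cite{Jo} that the rotation number grows unless the cocycle is uniformly hyperbolic; compare also \cite{ABD12}.

\begin{lem}\label{l.steer}
Let $A\in\cC\setminus\UH$ have the lift $F$, and let $0<\sigma<1/4$. There is $m\ge1$ such that
$$(F+\sigma)^{km}_x(t)-(F-\sigma)^{km}_x(t)\ge k\qquad\text{for all }x\in X,\ t\in\R,\ k\ge1.$$
In particular, $\rho_{F+\sigma}-\rho_{F-\sigma}\ge1/m$.
\end{lem}

\begin{proof}
Write $p_n=(F+\sigma)^n_x(t)$, $q_n=(F-\sigma)^n_x(t)$ and $\ell_n=p_n-q_n$. If $\ell_n\ge k$ for an integer $k$, then $\ell_{n+1}\ge k+2\sigma$. We claim that there are $x$ and $N\ge1$ such that $\ell_{N+1}>1$ for all $t$.

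Suppose not. Given $x$ and $N$, choose $t$ with $\ell_{N+1}\le1$. Then $2\sigma\le\ell_n<1$ for $1\le n\le N$. The map $F_{T^Nx}$ sends $[p_N,q_N+1]$ onto an interval of length at least $2\sigma$ and is $\|A\|_{C^0}^2$-Lipschitz. Hence $\sin\pi\ell_N\ge c$ for some $c>0$ independent of $x$ and $N$.

For $1\le n<N$, the matrix of $A(T^nx)$ from the basis $(\ee(q_n),\ee(p_n))$ to the basis $(\ee(q_{n+1}),\ee(p_{n+1}))$ is
$$\pm\begin{bmatrix}r\sin\pi(\ell_{n+1}-\sigma)&r'\sin\pi\sigma\\ r\sin\pi\sigma&r'\sin\pi(\ell_{n+1}-\sigma)\end{bmatrix}$$
for some $r,r'>0$. On matrices $M$ with positive entries and positive determinant, the quantity $M_{11}M_{22}/\det M$ is supermultiplicative. For the matrix above it is at least $(\cos\pi\sigma)^{-2}$. For the product of these $N-1$ matrices we obtain
$$(\cos\pi\sigma)^{-2(N-1)}\le\frac{M_{11}M_{22}}{\det M}\le\frac{\|A^{N-1}(Tx)\|^2}{\sin\pi\ell_1\,\sin\pi\ell_N}.$$
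Since $\ell_1=2\sigma$ and $x,N$ are arbitrary, $A\in\UH$. This contradiction proves the claim.

The points $x$ as in the claim form a nonempty open set, which every orbit enters within a bounded time. Since integer lower bounds on $\ell_n$ persist, there is $m$ with $\ell_m\ge1$ for all $x$ and $t$. The case of general $k$ follows by induction, because the lifts are increasing and commute with integer translations.
\end{proof}

We also need towers, with no assumption on dimension. The following lemma is a case of the uniform Rokhlin property of Niu \cite{Niu}. We include a proof using the Voronoi tilings of \cite{GLT}.

\begin{lem}\label{l.tower}
For $N\ge1$ and $\gamma>0$ there is a compact set $V$ such that $V,TV,\dots,T^{N-1}V$ are disjoint and their union has measure at least $1-\gamma$ for every $\mu\in\cM$.
\end{lem}

\begin{proof}
Let $L\ge(2N+1)/\gamma$. As $T$ has no periodic points, there is a continuous $\beta\ge0$, not identically zero, whose support is disjoint from its first $L$ iterates. For $j\in\Z$ and $t\in\R$ put
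$$d_j(x,t)=(t-j)^2+1/\beta(T^jx)\in(0,\infty],\qquad I_j(x)=\{t:d_j(x,t)\le d_l(x,t)\text{ for all }l\in\Z\}.$$
By minimality, $\min_ld_l(x,t)$ is uniformly bounded. So $I_j(x)$ lies within bounded distance of $j$, and is empty unless $\beta(T^jx)>0$. The difference of two distinct finite functions $d_j(x,\cdot)$ is affine and nonconstant, so the $I_j(x)$ are intervals with disjoint interiors that cover $\R$. Also $I_j(Tx)=I_{j+1}(x)-1$.

Let $V$ be the set of $x$ such that $[0,N]\subset I_j(x)$ for some $j\in N\Z$. It is closed, and its first $N$ iterates $V,\dots,T^{N-1}V$ are disjoint. The point $T^nx$ lies in one of them unless $n$ is within distance $N$ of an endpoint of some $I_j(x)$. These endpoints have upper density at most $1/L$, so the exceptional $n$ have upper density at most $\gamma$. The ergodic theorem completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t.cocycle}(a)}

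Call a set \emph{null} if it has measure zero for every $\mu\in\cM$. We use Lindenstrauss's theorem \cite[Theorem 6.2]{Li}: if an infinite minimal system has mean dimension zero, then every point has arbitrarily small open neighborhoods with null boundary.

By Lemma~\ref{l.basic}(ii), only the approximation statements need proof. Let $\rho_F\in\overline\cL$ and $0<\eps<1/4$.

Suppose first that $\rho_{F+\eps}(\mu)=\rho_F(\mu)$ for some $\mu$. By monotonicity and Lemma~\ref{l.steer}, $R_sA\in\UH$ for $0<s<\eps$. By Lemma~\ref{l.basic}(ii) and continuity, all these cocycles have rotation function $\rho_F$, and we are done. The same applies with $-\eps$ in place of $\eps$. Since $\cM$ is compact, we may therefore assume that for some $\delta>0$,
$$\rho_{F+\eps}-\rho_F\ge2\delta,\qquad\rho_F-\rho_{F-\eps}\ge2\delta.$$

Let $\Lambda=1+\log\|A\|_{C^0}$ and $\gamma=\eps/(36\Lambda)$. Choose $\phi\in\Gamma$ with $\|\rho_F-\hat\phi\|<\gamma\delta$, taking $\hat\phi=\rho_F$ if $\rho_F\in\cL$. By Lemma~\ref{l.basic}(iii) we may assume $\phi=0$. It is enough to find $B\in\UH$ with rotation function $0$ and $\|B-A\|_{C^0}=O(\eps)$, where the implied constant depends only on $\|A\|_{C^0}$. By Lemma~\ref{l.basic}(i) there is $C$ such that, for all $x,t$ and $n\ge0$,
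\begin{equation}\label{e.drift}
|F^n_x(t)-t|\le\gamma\delta n+C,\quad(F+\eps)^n_x(t)\ge t+\delta n-C,\quad(F-\eps)^n_x(t)\le t-\delta n+C.
\end{equation}
For $N\ge1$ put $K=\gamma\delta N+C+1$ and $M=\lceil(2K+C)/\delta\rceil$. Fix $N$ so large that $M\le3\gamma N$ and $(\log2)/N\le\gamma$.

\smallskip
\emph{Step 1: a section that is not much contracted.}
Take $V$ from Lemma~\ref{l.tower}. Cover it by finitely many small open sets with null boundary, and make these disjoint. This gives Borel sets $V_1,\dots,V_p$ with null boundary that cover $V$ and for which all the sets $T^jV_i$, $0\le j<N$, are disjoint. If the sets are small enough, there are $t_i\in[0,1)$ with
$$|A^N(x)\ee(t_i)|\ge1/2\qquad(x\in V_i).$$
Indeed, we may take the direction most expanded by $A^N$ at one point of $V_i$.

Define $g_0(T^jx)=F^j_x(t_i)$ for $x\in V_i$ and $0\le j<N$, and $g_0=0$ elsewhere. Then $|g_0|\le K$ by \eqref{e.drift}. The function $\lambda(x,t)=\log|A(x)\ee(t)|$ satisfies $|\lambda|\le\Lambda$. Summing it along the columns of the tower gives
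\begin{equation}\label{e.g0}
\int\lambda(x,g_0(x))\,d\mu\ge-\frac{\log2}N-\Lambda\gamma\ge-2\Lambda\gamma\qquad(\mu\in\cM).
\end{equation}
The function $g_0$ is continuous off the closed null set $\bigcup_{i,j}T^j\partial V_i$. The measure of a closed set is upper semicontinuous in $\mu$. So by Dini's theorem this null set has an open neighborhood $O$ with $\mu(O)\le\gamma/N$ for all $\mu\in\cM$. By Tietze's theorem, there is a continuous $g$ with $|g|\le K$ and $g=g_0$ off $O$.

\smallskip
\emph{Step 2: making the section almost invariant.}
We use the shortest path solution of a system of difference inequalities. Define increasing homeomorphisms of $\R$ by
$$G_{n,x}=(F+\eps)^n_{T^{-n}x}\quad(n\ge0),\qquad G_{n,x}=\big((F-\eps)^{|n|}_x\big)^{-1}\quad(n<0),$$
and set
$$u(x)=\inf_{n\in\Z}G_{n,x}\big(g(T^{-n}x)\big).$$
By \eqref{e.drift}, $G_{n,x}(t)\ge t+\delta|n|-C$. Hence the terms with $|n|\ge M$ are at least $K$, while the term with $n=0$ is $g(x)\le K$. So the infimum is a minimum over $|n|\le M$, and $u$ is continuous. For each $n$ we have $G_{n+1,Tx}=F_x\circ G_{n,x}\pm\eps$. Taking infima, we find that
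$$\theta(x):=u(Tx)-F_x(u(x))\quad\text{satisfies}\quad|\theta|\le\eps.$$

Let $x\in V_i$ be such that the column $x,\dots,T^{N-1}x$ avoids $O$. Along this column $g=g_0$ is an orbit of $F$. If $y=T^jx$ with $M\le j<N-M$, monotonicity gives $G_{n,y}(g(T^{-n}y))\ge g(y)$ for $|n|\le M$, so $u(y)=g_0(y)$. The columns that meet $O$ have total measure at most $N\mu(O)$. Therefore
$$\mu\{u\ne g_0\}\le\gamma+2M/N+N\mu(O)\le8\gamma.$$
Together with \eqref{e.g0}, this gives
\begin{equation}\label{e.u}
\int\lambda(x,u(x))\,d\mu\ge-18\Lambda\gamma=-\eps/2\qquad(\mu\in\cM).
\end{equation}

\smallskip
\emph{Step 3: the perturbation.}
Let
$$B(x)=R_{\theta(x)}A(x)R_{u(x)}\begin{bmatrix}e^\eps&0\\0&e^{-\eps}\end{bmatrix}R_{-u(x)}.$$
Then $\|B-A\|_{C^0}=O(\eps)$ and
$$B(x)\ee(u(x))=\pm e^{\eps+\lambda(x,u(x))}\ee(u(Tx)).$$
By \eqref{e.u} and (U), $\|B^n(x)\|\ge e^{\eps n/4}$ for all $x$ and all large $n$. So $B\in\UH$. The lift of $B$ close to $F$ preserves the graph of the bounded function $u$, so its rotation function is $0$.\qed

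\subsection{Proof of Theorem \ref{t.cocycle}(b): the labels are dense}

Choose $0<\sigma<1/4$ such that $R_\theta A\in\overline\UH$ for every continuous $\theta:X\to[-\sigma,\sigma]$. Then $\rho_{F+\theta}\in\overline\cL$ for all these $\theta$. Take $m$ from Lemma~\ref{l.steer} and put $\bar\rho=\frac12(\rho_{F+\sigma}+\rho_{F-\sigma})$. We show that
\begin{equation}\label{e.ball}
\bar\rho+\hat g\in\overline\cL\qquad\text{whenever }\|g\|_{C^0}\le1/(2m).
\end{equation}
Since $\overline\cL$ is a closed group, it then contains every $\hat g$, and so equals $\Aff(\cM)$.

Let $n$ be a multiple of $m$. For $|s|\le\sigma$ put
$$r(x,s)=\tfrac1n(F+s)^n_x(0),\qquad q(x,s)=r(x,s)-\tfrac12\big(r(x,\sigma)+r(x,-\sigma)\big)-g(x).$$
The function $q$ is increasing and uniformly Lipschitz in $s$, and $q(x,-\sigma)\le0\le q(x,\sigma)$ by Lemma~\ref{l.steer}. Hence, for small $\kappa>0$, the maps
$$s\mapsto(1-\kappa/n)s-\kappa q(x,s)$$
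are increasing self-maps of $[-\sigma,\sigma]$ with Lipschitz constant at most $1-\kappa/n$. The contraction principle gives a continuous $\theta:X\to[-\sigma,\sigma]$ with
$$\theta(Tx)=(1-\kappa/n)\theta(x)-\kappa q(x,\theta(x)).$$
Integrating this identity gives $|\int q(x,\theta(x))\,d\mu|\le1/n$ for all $\mu\in\cM$. It also shows that $\theta\circ T-\theta=O(\kappa)$. So, for $\kappa$ small enough,
$$\big|\tfrac1n(F+\theta)^n_x(0)-r(x,\theta(x))\big|\le1/n\qquad(x\in X).$$
Applying \eqref{e.rho} to $F+\theta$ and $F\pm\sigma$, we get $\|\rho_{F+\theta}-\bar\rho-\hat g\|\le4/n$. Letting $n\to\infty$ proves \eqref{e.ball}.\qed

\subsection{Proof of Theorem \ref{t.cocycle}(b): the mean dimension is zero}

For a finite open cover $\cW=(W_i)_{i=1}^p$ and a set $J$ of three indices, called a \emph{triple}, write $W_J=\bigcap_{i\in J}W_i$. A \emph{shrinking} of $\cW$ is an open cover $(W_i')_{i=1}^p$ with $W_i'\subset W_i$. Partitions of unity subordinate to $\cW$ are taken with $\supp w_i\subset W_i$.

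We need the disk adjustment lemma of \cite[Section 2.4]{ABD09}. Let $d$ be the hyperbolic metric on the upper half-plane, so that $d(M\cdot\ii,\ii)=2\log\|M\|$. Given $M_0,\dots,M_{N-1}\in\SL$ and a point $\zeta$ of the half-plane, the lemma provides $\tilde M_0,\dots,\tilde M_{N-1}\in\SL$, depending continuously on these data, such that
\begin{equation}\label{e.adjust}
\tilde M_{N-1}\cdots\tilde M_0\cdot\ii=\zeta,\qquad\|\tilde M_jM_j^{-1}-I\|\le\exp\Big(\frac{d(M_{N-1}\cdots M_0\cdot\ii,\zeta)}{2N}\Big)-1.
\end{equation}

\begin{lem}\label{l.columns}
Let $A\in\cC\setminus\UH$ and $\eps>0$. There are $N\ge1$ and a finite open cover $\cU$ with the following property. For every finite open cover $\cW$ refining $\cU$ there are continuous maps $B_0,\dots,B_{N-1}:X\to\SL$ such that $\|B_j(x)-A(T^jx)\|<\eps$ for all $x$ and $j$, and $B_{N-1}(x)\cdots B_0(x)$ is a rotation whenever $x\notin\bigcup_JW_J$.
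\end{lem}

\begin{proof}
Let $\sigma>0$ be small, take $m$ from Lemma~\ref{l.steer}, and put $\omega=\|A\|_{C^0}$. For $\mathbf s\in[-\sigma,\sigma]^n$ write
$$\Pi(x,\mathbf s)=R_{s_{n-1}}A(T^{n-1}x)\cdots R_{s_0}A(x).$$
We first show that for every $x$ and $n\ge m$ there is $\mathbf s$ with $\|\Pi(x,\mathbf s)\|\le2\omega^{m+2}$. This is the Ma\~n\'e--Bochi cancellation, as used in \cite{AB}.

For $0\le j\le n-m$ let $P_j=A^j(x)$ and $Q_j=A^{n-m-j}(T^{j+m}x)$. The ratio $\|P_j\|/\|Q_j\|$ starts at most $1$, ends at least $1$, and changes by a factor of at most $\omega^2$ at each step. Choose $j$ for which it lies in $[\omega^{-2},\omega^2]$. By Lemma~\ref{l.steer} and the intermediate value theorem, there is $s\in[-\sigma,\sigma]$ such that $Y=(R_sA)^m(T^jx)$ sends the image of the direction most expanded by $P_j$ to the direction most contracted by $Q_j$. In suitable orthonormal bases,
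$$Q_jYP_j=\begin{bmatrix}\|Q_j\|^{-1}&0\\0&\|Q_j\|\end{bmatrix}\begin{bmatrix}y_1&y_2\\0&y_3\end{bmatrix}\begin{bmatrix}\|P_j\|&0\\0&\|P_j\|^{-1}\end{bmatrix},\qquad|y_i|\le\omega^m.$$
The three possibly nonzero entries of this product are at most $\omega^{m+2}$ in modulus, which proves the bound.

Fix $n\ge m$ with $2\omega^{m+2}<e^{\sigma n}$ and $k\ge1$ with $\omega\le e^{\sigma k}$, and let $N=kn$. Divide $\{0,\dots,N-1\}$ into $k$ consecutive blocks of length $n$, numbered $l=0,\dots,k-1$. For each $x$ there is $\mathbf s\in[-\sigma,\sigma]^N$ such that the factor of $\Pi(x,\mathbf s)$ belonging to each block has norm less than $e^{\sigma n}$. The same $\mathbf s$ works on a neighborhood of $x$. Let $\cU$ be a finite cover by such neighborhoods.

Let $\cW$ refine $\cU$, let $\mathbf s^i$ be a vector that works on $W_i$, and let $(w_i)$ be a partition of unity subordinate to $\cW$. Divide $[0,k]$ into consecutive intervals $I_i(x)$ of lengths $kw_i(x)$. On the block $l$ define
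$$\mathbf s(x)=\sum_i\big|I_i(x)\cap[l,l+1]\big|\,\mathbf s^i.$$
This gives a continuous map $\mathbf s:X\to[-\sigma,\sigma]^N$. If $x$ lies in at most two sets of $\cW$, then on every block but at most one, $\mathbf s(x)$ agrees with some $\mathbf s^i$ for which $x\in W_i$. For such $x$, the matrix $\Pi=\Pi(x,\mathbf s(x))$ satisfies $\|\Pi\|\le e^{\sigma N}\omega^n\le e^{2\sigma N}$.

For every $x$, let $\zeta(x)$ be the point on the geodesic from $\Pi\cdot\ii$ to $\ii$ whose distance from $\Pi\cdot\ii$ is $\min\{d(\Pi\cdot\ii,\ii),4\sigma N\}$. Apply \eqref{e.adjust} to $M_j=R_{s_j(x)}A(T^jx)$ and $\zeta(x)$, and let $B_j(x)=\tilde M_j$. Then $B_j(x)=A(T^jx)+O(\sigma)$. If $x\notin\bigcup_JW_J$, then $\zeta(x)=\ii$, so the product fixes $\ii$ and is a rotation.
\end{proof}

Now let $A\in\cC\setminus\UH$ have an open neighborhood $\mathcal N\subset\overline\UH$. We may assume $\log\|B\|_{C^0}\le\Lambda$ on $\mathcal N$ for some $\Lambda$. Fix $\eps>0$ and $0<\tau\le1/8$, both small in terms of $\mathcal N$, and take $N$ and $\cU$ from Lemma~\ref{l.columns}. Put $C=(N\Lambda+1)/\tau$. In Steps 1--3, $\gamma>0$ is arbitrary and $V$ is any set as in Lemma~\ref{l.tower}. Write
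$$t_\mu(\cW)=\sum_J\mu(V\cap W_J).$$

\smallskip
\emph{Step 1: if $\cW$ refines $\cU$ and $Z:X\to\overline\D$ is continuous, then there is a continuous $u:X\to\partial\D$ such that}
\begin{equation}\label{e.key}
\int_V\Big(\re(\bar Zu)+\frac{|Z|}8\Big)d\mu\ge-C\big(\gamma+t_\mu(\cW)\big)\qquad\text{for all }\mu\in\cM.
\end{equation}

Let $S_Z$ be the symmetric traceless matrix $w\mapsto Z\bar w$ on $\mathbb C=\R^2$. If $Z=|Z|e^{\ii\vartheta}$, then
$$|e^{\tau S_Z}\ee(t)|^2=\cosh(2\tau|Z|)+\cos(2\pi t-\vartheta)\sinh(2\tau|Z|).$$
Half the logarithm of the right side, as a function of $\tau|Z|$, has second derivative at most $2$. Hence
\begin{equation}\label{e.taylor}
\log|e^{\tau S_Z}\ee(t)|\le\tau\re(\bar Ze^{2\pi\ii t})+\tau^2|Z|^2\le\tau\Big(\re(\bar Ze^{2\pi\ii t})+\frac{|Z|}8\Big).
\end{equation}
With the maps $B_j$ of Lemma~\ref{l.columns}, define for $x\in V$
$$A'(x)=B_0(x)e^{\tau S_{Z(x)}},\qquad A'(T^jx)=B_j(x)\quad(0<j<N).$$
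Extend $\log(A^{-1}A')$ continuously from the compact tower to $X$ without increasing its norm. As $\eps$ and $\tau$ are small, this gives $A'\in\mathcal N$.

Choose $B\in\mathcal N\cap\UH$ so close to $A'$ that $\log|B^N(x)v|\le\log|(A')^N(x)v|+\gamma$ for all $x$ and all unit vectors $v$. Let $\psi:X\to\R/\Z$ be the unstable direction of $B$, and put $u=e^{2\pi\ii\psi}$. Summing along the columns, we obtain for every $\mu\in\cM$
$$0<\int\log|B(x)\ee(\psi(x))|\,d\mu\le\int_V\log|(A')^N(x)\ee(\psi(x))|\,d\mu+(1+\Lambda)\gamma.$$
On $V\setminus\bigcup_JW_J$, the matrix $(A')^N(x)$ is a rotation times $e^{\tau S_{Z(x)}}$, so \eqref{e.taylor} bounds the last integrand. On the rest of $V$, that integrand is at most $N\Lambda$, while the right side of \eqref{e.taylor} is at least $-1$. This proves \eqref{e.key}.

\smallskip
\emph{Step 2: let $\cW$ refine $\cU$, let $\mathcal Y=(Y_i)$ be any finite open cover, and let $J$ be a triple. Then $\mathcal Y$ has a shrinking $\mathcal Y'$ such that}
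\begin{equation}\label{e.triple}
\tfrac{21}{20}\,\mu(V\cap Y_J')\le\mu(V\cap Y_J)+C\big(\gamma+t_\mu(\cW)\big)\qquad\text{for all }\mu\in\cM.
\end{equation}

Let $(v_i)$ be a partition of unity subordinate to $\mathcal Y$. Let $\chi:X\to[0,1]$ be continuous, equal to $1$ on $\bigcap_{i\in J}\supp v_i$, and equal to $0$ off $Y_J$. Let $z_i$, $i\in J$, be the three cube roots of unity, and let $z_i=0$ for $i\notin J$. Apply Step 1 to $Z=\chi\sum_iv_iz_i$. With the resulting $u$, put
$$c_i=\max\{0,\tfrac14+\re(\bar z_iu)\},\qquad g=\sum_iv_ic_i,\qquad Y_i'=\{v_i>0\}\cap\big(\{c_i>0\}\cup\{g<\tfrac1{16}\}\big).$$
The open sets $Y_i'\subset Y_i$ cover $X$, because wherever $g\ge1/16$ some $v_ic_i$ is positive. Since $|u|=1$, at every point some $i\in J$ has $\re(\bar z_iu)\le-1/2$, and thus $c_i=0$. It follows that
\begin{equation}\label{e.inclusion}
Y_J'\subset Y_J\cap\{\chi=1\}\cap\{g<\tfrac1{16}\}.
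\end{equation}

Let $G=V\cap Y_J\cap\{g\ge1/16\}$ and $h=C(\gamma+t_\mu(\cW))$. We have $0\le g\le5/4$ and
$$\chi g\ge\re(\bar Zu)+\chi/4\ge\re(\bar Zu)+|Z|/8+\chi/8.$$
So \eqref{e.key} gives
$$\frac18\int_V\chi\,d\mu-h\le\int_V\chi g\,d\mu\le\frac1{16}\int_V\chi\,d\mu+\frac54\mu(G).$$
By \eqref{e.inclusion}, this implies $\mu(G)\ge\frac1{20}\mu(V\cap Y_J')-h$. Also by \eqref{e.inclusion}, $\mu(V\cap Y_J')\le\mu(V\cap Y_J)-\mu(G)$. These two inequalities give \eqref{e.triple}.

\smallskip
\emph{Step 3: if $\cW=(W_i)_{i=1}^p$ refines $\cU$ and $q=\binom p3$, then $\cW$ has a shrinking $\cW^*$ with $t_\mu(\cW^*)\le21qC\gamma$ for all $\mu\in\cM$.}

Let $(w_i)$ be a partition of unity subordinate to $\cW$. Define two shrinkings by
$$W_i^1=\big\{w_i>\tfrac34\max_jw_j\big\},\qquad W_i^2=\big\{2^iw_i>\tfrac34\max_j2^jw_j\big\}.$$
If $i>j$ and $x\in W^1_i$, then $2^iw_i(x)>\frac32\,2^jw_j(x)$, so $x\notin W_j^2$. Hence $W_J^1\cap W_J^2=\emptyset$ for every triple $J$, and
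\begin{equation}\label{e.disjoint}
t_\mu(\cW^1)+t_\mu(\cW^2)\le t_\mu(\cW).
\end{equation}
Starting from $\mathcal Y=\cW^2$, apply Step 2 to each of the $q$ triples in turn, always with $\cW^1$ in the error term. Since shrinking a cover can only decrease its overlaps, the final cover $\cW'$ satisfies
$$\tfrac{21}{20}\,t_\mu(\cW')\le t_\mu(\cW)+qC\big(\gamma+t_\mu(\cW^1)\big).$$
By \eqref{e.disjoint}, $t_\mu(\cW^1)\le t_\mu(\cW)-t_\mu(\cW')$. Therefore
$$\big(\tfrac{21}{20}+qC\big)\,t_\mu(\cW')\le(1+qC)\,t_\mu(\cW)+qC\gamma\qquad(\mu\in\cM).$$
The cover $\cW'$ does not depend on $\mu$ and has the same index set as $\cW$, so we can iterate. The resulting upper bounds for $\sup_\mu t_\mu$ converge to $20qC\gamma$, which proves the assertion.

\smallskip
\emph{Step 4: conclusion.}
Let $\cU_0$ be any finite open cover and let $n\ge1$. Start with a cover that refines both $\cU$ and $\cU_0^n$, and let $q$ be its number of triples. Each of the sets $V,TV,\dots,T^{N-1}V$ satisfies the conclusion of Lemma~\ref{l.tower}. Applying Step 3 to each of them in turn, we get a shrinking $\cW$ with
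$$\sum_J\mu(W_J)\le21NqC\gamma+q\gamma\qquad(\mu\in\cM).$$
Choose $\gamma$ so that the right side is less than $1/n$.

Let $w=(w_i)$ be a partition of unity subordinate to $\cW$, viewed as a map into a simplex. Let $\nu(x)$ be the number of triples $J$ with $x\in\bigcap_{i\in J}\supp w_i$. Then $w(x)$ lies in a face of dimension at most $1+\nu(x)$. The function $\nu$ is upper semicontinuous and $\int\nu\,d\mu<1/n$ for all $\mu\in\cM$. By (U), for large $K$ we have $\sum_{j<nK}\nu(T^jx)\le K$ for all $x$. So the map
$$x\mapsto\big(w(x),w(T^nx),\dots,w(T^{(K-1)n}x)\big)$$
takes values in a polyhedron of dimension at most $2K$.

This polyhedron is covered by the open sets on which one prescribed coordinate in each of the $K$ factors is positive. The preimages of these sets refine $\cU_0^{nK}$. The cover of the polyhedron has an open refinement of multiplicity at most $2K+1$, and pulling it back gives $\mathcal D(\cU_0^{nK})\le2K$. Thus $\lim_j\mathcal D(\cU_0^j)/j\le2/n$. Since $n$ and $\cU_0$ are arbitrary, $\mdim T=0$.\qed

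\subsection{A projection lemma}

To return to operators, we must conjugate a general perturbation to one of CMV or Jacobi form. Projection lemmas of this kind go back to \cite{ABD09}; see also \cite{ABD12,Jun,DL}. The following version covers both cases.

Let $\Omega$ be an open subset of a finite-dimensional real vector space. Let $\mathcal A:X\times\Omega\to\SL$ be differentiable in the second variable, with $\mathcal A$ and its derivative $D_2\mathcal A$ continuous. For $f\in C^0(X,\Omega)$ put $A(x)=\mathcal A(x,f(x))$. Let $\mathfrak v(x)\subset\mathfrak{sl}(2,\R)$ be the range of the linear map $D(x)=A(x)^{-1}D_2\mathcal A(x,f(x))$, and let
$$\mathfrak v_j(x)=A^j(x)^{-1}\mathfrak v(T^jx)A^j(x).$$

\begin{lem}\label{l.projection}
Suppose $\mathfrak v_0(x)+\mathfrak v_1(x)+\mathfrak v_2(x)=\mathfrak{sl}(2,\R)$ for some $x\in X$. Then for every $\eps>0$, every cocycle $B$ close enough to $A$ has the form
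$$B(x)=e^{-\xi(Tx)}\mathcal A(x,f'(x))e^{\xi(x)},$$
where $\xi\in C^0(X,\mathfrak{sl}(2,\R))$, $f'\in C^0(X,\Omega)$, $\|\xi\|_{C^0}<\eps$ and $\|f'-f\|_{C^0}<\eps$.
\end{lem}

\begin{proof}
Near $(0,0)$, consider the $C^1$ map between Banach spaces of continuous functions given by
$$(\xi,g)\mapsto\log\big(A(x)^{-1}e^{-\xi(Tx)}\mathcal A(x,f(x)+g(x))e^{\xi(x)}\big).$$
Its derivative at $(0,0)$ is $(\xi,g)\mapsto(1-U)\xi+Dg$, where $U\xi(x)=A(x)^{-1}\xi(Tx)A(x)$. By Graves's theorem \cite{Gr}, a $C^1$ map with surjective derivative at a point sends each neighborhood of that point onto a neighborhood of its image. So it suffices to prove that the derivative is surjective.

Since $U^j-1=(U-1)(1+\dots+U^{j-1})$, the range of the derivative contains $U^jDg$ for all $j\ge0$ and all $g$. The spanning hypothesis holds on an open set. By minimality, there is therefore $m$ such that for every $x$ the linear map
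$$(p_0,\dots,p_m)\mapsto\sum_{j=0}^mA^j(x)^{-1}\big(D(T^jx)p_j\big)A^j(x)$$
is onto $\mathfrak{sl}(2,\R)$. It has a right inverse depending continuously on $x$. Thus any $\eta\in C^0(X,\mathfrak{sl}(2,\R))$ is the image of continuous functions $p_j$, and $\eta=\sum_jU^jD(p_j\circ T^{-j})$.
\end{proof}

If $A\in\cC$ and $\eps$ is small, the conjugacy $e^\xi$ has a lift close to the identity. So $B$ and $\mathcal A(\cdot,f'(\cdot))$ have the same rotation function.

\section{Proof of results}

\subsection{Proof for CMV matrices}

Call $f\in C^0(X,\D)$ \emph{regular} if $|f|$ is not constant. Regular maps are dense.

\begin{lem}\label{l.cmv}
If $f$ is regular, then Lemma~\ref{l.projection} applies to $\mathcal A(x,\alpha)=P_\alpha R_s$ for every $s\in\R$.
\end{lem}

\begin{proof}
Write $P=P_{f(x)}$ and $P'=P_{f(Tx)}$. We use the nondegenerate, conjugation invariant form $\tr(YY')$ on $\mathfrak{sl}(2,\R)$. The plane $\mathfrak v(x)$ consists of the matrices $R_{-s}P^{-1}SR_s$ with $S$ symmetric and $\tr(P^{-1}S)=0$. Since $\tr(R_{1/2}S)=0$, it is the orthogonal complement of $R_{-s}R_{1/2}PR_s$. Hence $A(x)\mathfrak v(x)A(x)^{-1}$ is the orthogonal complement of $PR_{1/2}$.

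If the planes $\mathfrak v_0(x)$ and $\mathfrak v_1(x)$ coincide, then $PR_{1/2}$ and $R_{-s}R_{1/2}P'R_s$ are proportional. Both have determinant $1$, so $\|P\|=\|P'\|$. As $\|P_\alpha\|^2=(1+|\alpha|)/(1-|\alpha|)$, this means $|f(x)|=|f(Tx)|$. By minimality this fails at some $x$, and there the two planes span $\mathfrak{sl}(2,\R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cmv}]
We identify $\Sigma_f$ with $\{s\in\R:A_{f,s}\notin\UH\}$. The letter $I$ ranges over nondegenerate compact intervals with rational endpoints. By Lemmas~\ref{l.projection} and~\ref{l.cmv}, we have:
\begin{itemize}
\item[$(*)$] If $f$ is regular and $B_k\to A_{f,s}$, then there are $f_k\to f$ such that, for large $k$, the cocycle $A_{f_k,s}$ is conjugate to $B_k$ and has the same rotation function.
\end{itemize}

(c) Assume $\mdim T=0$. For each $I$ and each $\ell\in\cL$, let
\begin{align*}
O_I&=\{f:\rho_f(I)\cap\overline\cL=\emptyset\}\cup\{f:I\not\subset\Sigma_f\},\\
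O_{I,\ell}&=\{f:\ell\notin\rho_f(I)\}\cup\{f:\rho_f(s)=\ell\text{ for some }s\notin\Sigma_f\}.
\end{align*}
These sets are open, by the continuity of $\rho$, the openness of $\UH$, and Lemma~\ref{l.basic}(ii). In each line, a regular $f$ outside the first set is a limit of elements of the second, by Theorem~\ref{t.cocycle}(a) and $(*)$. So the sets are also dense.

Let $f$ belong to all of them. Then every $\ell\in\cL$ in the range of $\rho_f$ labels a gap. An interior point $s$ of $\Sigma_f$ lies in some $I\subset\Sigma_f$, and $f\in O_I$ gives $\rho_f(s)\notin\overline\cL$. Conversely, the set $\{s:\rho_f(s)\notin\overline\cL\}$ is open, and it is contained in $\Sigma_f$ by Lemma~\ref{l.basic}(ii).

(a) By (c), the generic spectrum has empty interior. It is also compact and nonempty and has no isolated points, so it is a Cantor set.

(b) Let $\cO$ be the complement of $\overline\UH$ in the space of cocycles. It is open and invariant under conjugacy. If $A_{f,s}\in\cO$, then $s$ is an interior point of $\Sigma_f$. By Theorem~\ref{t.cocycle}(b), every $A\in\cC\setminus\UH$ lies in the closure of $\cO$. So by $(*)$, if $f$ is regular and $s\in\Sigma_f$, there are $f_k\to f$ with $A_{f_k,s}\in\cO$.

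Since the spectrum is never empty, the open set $\{f:A_{f,s}\in\cO\text{ for some }s\}$ is dense. It contains no $f$ with Cantor spectrum. In the same way, each set
$$\{f:I\cap\Sigma_f=\emptyset\}\cup\{f:A_{f,s}\in\cO\text{ for some }s\in I\}$$
is open and dense. If $f$ belongs to all of these, every $I$ that meets $\Sigma_f$ contains an interior point of $\Sigma_f$. Hence $\Sigma_f$ is the closure of its interior.
\end{proof}

\subsection{Proof for Jacobi matrices}

Call $b\in C^0(X,\R)$ \emph{regular} if it is not constant. Regular maps are again dense.

\begin{lem}\label{l.jacobi}
If $b$ is regular, then for every $E\in\R$, Lemma~\ref{l.projection} applies to $A=A_{b,E}$, with the value of $b$ as the parameter.
\end{lem}

\begin{proof}
A computation gives $A(x)^{-1}\partial_bA(x)=\left[\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right]$. So $\mathfrak v_j(x)$ is spanned by a nilpotent matrix whose kernel is the line through $A^j(x)^{-1}(0,1)$. Three nonzero nilpotent matrices with distinct kernels span $\mathfrak{sl}(2,\R)$, since they define three distinct points on a nondegenerate conic. The images under $A(x)$ of the kernels for $j=0,1,2$ are the lines through
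$$(1,0),\qquad(0,1),\qquad(1,E-b(Tx)).$$
They are distinct at any $x$ with $b(Tx)\ne E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.jacobi}]
By Lemma~\ref{l.jacobi}, statement $(*)$ holds with $(b,E)$ in place of $(f,s)$. The proof of Theorem~\ref{t.cmv} now applies word for word.
\end{proof}

\subsection{Proof of Proposition \ref{p.examples}}

(i) Let $b_1$ be the first Betti number. The pairs $(\psi,\phi)$ in the definition of $\Gamma$ form a group. Taking the homotopy class of $\psi$ maps this group into $\Z^{b_1}$. On the kernel, $\phi$ is a real coboundary plus an integer. Hence $\cL$ is generated by at most $b_1+1$ elements.

Distinct ergodic measures are linearly independent, so evaluation at $k$ of them maps $\Aff(\cM)$ onto $\R^k$. A dense subgroup of $\R^k$ needs at least $k+1$ generators. Thus $k\le b_1$.

(ii) Starting from $(X_0,T_0)=(Y,S)$, we construct
$$X_n=X_{n-1}\times\R/\Z,\qquad T_n(x,t)=(T_{n-1}x,\,t+\phi_n(x)).$$
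Write $\Gamma_{n-1}$ for the group $\Gamma$ of $T_{n-1}$. If $T_{n-1}$ is minimal, then $T_n$ is minimal provided that $k\phi_n\notin\Gamma_{n-1}$ for all integers $k\ne0$ (see \cite{Pa}). The constants in $\Gamma_{n-1}$ correspond to topological eigenvalues and so form a countable group. Hence, for any given $\phi\in C^0(X_{n-1},\R)$, the choice $\phi_n=\phi+\beta$ gives a minimal $T_n$ for all but countably many constants $\beta$.

We may therefore keep every $T_n$ minimal, take $\phi_1$ to be an irrational constant, and arrange by a diagonal enumeration that each element of a countable dense subset of each $C^0(X_m,\R)$ is a uniform limit of functions $\phi_n$. The inverse limit $(X,T)$ is minimal and fibers over the rotation by $\phi_1$. Each $\phi_n$ belongs to its group $\Gamma$, with the $n$-th circle coordinate as $\psi$. So $\Gamma$ is dense in $C^0(X,\R)$, and $\cL$ is dense in $\Aff(\cM)$.

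The factor map $\pi:X\to Y$ has a continuous right inverse. Pulling back refinements by this inverse shows that $\mathcal D(\cU^j)\le\mathcal D((\pi^{-1}\cU)^j)$ for every finite open cover $\cU$ of $Y$. Thus $\mdim T\ge\mdim S$.

Finally, every finite open cover $\cU$ of $X$ is refined by the pullback of a cover of some $X_n$. Then $\mathcal D(\cU^j)\le\dim X_n$ for all $j$. If $Y$ is finite-dimensional, this gives $\mdim T=0$.\qed

\end{document}
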